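\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\K}{\mathcal K}
\newcommand{\E}{\mathcal E}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\uE}{\underline E}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title[Exact crossed products and the strong Novikov conjecture]{Exact crossed products and the maximal strong relative Novikov conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

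\begin{abstract}
The strong Novikov conjecture fails for reduced group $C^*$-algebras. There remain its maximal version and the version of Baum, Guentner and Willett, which uses the minimal exact crossed product. We prove that these two conjectures, taken with coefficients, are equivalent for every countable group, and that the same is true of their relative versions for every homomorphism. The reason is that exact Morita compatible crossed products behave as if every group were amenable at infinity. We deduce injectivity in the Baum--Guentner--Willett conjecture for all direct limits of coarsely embeddable groups. We also show that the minimal exact group algebra can differ from the reduced one, and we construct a non-amenable action of a finitely generated group on a locally compact space whose full and reduced crossed products coincide.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

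The Novikov conjecture predicts that higher signatures are homotopy invariants. The operator algebraic approach deduces it from a strong Novikov conjecture, namely the injectivity of an assembly map
\[
K^\Gamma_*(\uE\Gamma,A)\longrightarrow K_*(A\rtimes\Gamma).
\]
To state this conjecture one has to choose a completion of $C_c(\Gamma,A)$. For an exact group the choice does not matter. Such a group acts amenably on $\beta\Gamma$ \cite{Oz}, and Higson \cite{Hig} showed that this gives injectivity for the reduced completion, hence for all completions. In this paper we determine what part of this mechanism is present in an arbitrary group.

The same choice arises for manifolds with boundary. Deng, Tian, Xie and Yu \cite{DTXY} attach to a homomorphism $h\colon G\to\Gamma$ a maximal relative assembly map
\[
\mu_{\max}\colon K^{G,\Gamma}_*(\uE G,\uE\Gamma,A)\longrightarrow K_*(C^*_{\max}(G,\Gamma,A)),
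\]
as well as reduced variants, and they state a strong relative Novikov conjecture for each. They prove these conjectures when $\Gamma$ embeds coarsely into Hilbert space and $\ker h$ satisfies a form of the Baum--Connes conjecture; see also \cite{TXY}. The reduced conjectures cannot hold in general. OpenAI \cite{OAI} has constructed a torsion-free group whose reduced assembly map is not rationally injective, and one may take this group for $\Gamma$ and let $G$ be trivial.

One response is to pass to the maximal completion, as in \cite{DTXY,Yu}. Another is to enlarge the reduced completion as little as possible. Baum, Guentner and Willett \cite{BGW} proposed the second course after the counterexamples of \cite{HLS}. We recall their definition. Let $\K_\Gamma$ denote $\K(\ell^2\Gamma\otimes\ell^2\mathbb N)$ with the action $\Ad(\lambda\otimes1)$.

\begin{defn}
A \emph{crossed product} $\tau$ for $\Gamma$ assigns to each $\Gamma$-$C^*$-algebra $A$ a completion $A\rtimes_\tau\Gamma$ of $C_c(\Gamma,A)$. Its norm lies between the reduced and the maximal norm, and it is functorial for equivariant $*$-homomorphisms.
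\begin{enumerate}
\item $\tau$ is \emph{exact} if it preserves short exact sequences.
\item $\tau$ is \emph{Morita compatible} if the canonical isomorphism $(A\otimes\K_\Gamma)\rtimes_{\max}\Gamma\cong(A\rtimes_{\max}\Gamma)\otimes\K_\Gamma$ descends to the $\tau$-completions.
\end{enumerate}
\end{defn}

\begin{eg}\leavevmode
\begin{enumerate}
\item The maximal crossed product has both properties. The reduced one has both if and only if $\Gamma$ is exact.
\item There is a smallest crossed product $\E$ with both properties \cite{BGW}. The \emph{Baum--Guentner--Willett conjecture} asserts that
\[
\mu_\E\colon K^\Gamma_*(\uE\Gamma,A)\to K_*(A\rtimes_\E\Gamma)
\]
is an isomorphism for all coefficients $A$.
\end{enumerate}
\end{eg}

Throughout the paper, $G$ and $\Gamma$ are countable discrete groups, and \emph{$\tau$ denotes an exact and Morita compatible crossed product for $\Gamma$}. The main case is $\tau=\E$. Our first theorem makes no assumption on $\Gamma$.

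\begin{thmx}\label{thmA}
Let $B$ be a $\Gamma$-$C^*$-algebra. Suppose that there is an equivariant unital completely positive map from $\ell^\infty(\Gamma)$ to the center of the multiplier algebra of $B$. Then
\[
B\rtimes_{\max}\Gamma=B\rtimes_\tau\Gamma.
\]
\end{thmx}

For exact groups this follows from amenability at infinity. For non-exact groups the action on $\beta\Gamma$ is not amenable, but the conclusion persists. For example, $\ell^\infty(\Gamma,\K)\rtimes_\E\Gamma$ is always the maximal Roe algebra of $\Gamma$ in the sense of \cite{GWY}.

In Section 2 we define a relative group algebra $C^*_\tau(G,\Gamma,A)$ and a relative assembly map $\mu_\tau$ for every homomorphism $h$. Injectivity of $\mu_\tau$ is formally stronger than injectivity of $\mu_{\max}$. Our main result gives the converse.

\begin{thmx}\label{thmB}\leavevmode
\begin{enumerate}
\item The maximal assembly map of $\Gamma$ is injective for all coefficients if and only if the $\tau$-assembly map of $\Gamma$ is injective for all coefficients.
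\item For every homomorphism $h\colon G\to\Gamma$, the relative map $\mu_{\max}$ is injective for all coefficients if and only if the relative map $\mu_\tau$ is injective for all coefficients.
\end{enumerate}
Both statements remain true with rational injectivity in place of injectivity.
\end{thmx}

Thus the maximal strong Novikov conjecture with coefficients is, group by group, exactly the injectivity half of the Baum--Guentner--Willett conjecture.

Following \cite{DTXY}, we say that $h$ has the \emph{maximal good kernel property} if the maximal Baum--Connes conjecture with coefficients holds for each subgroup of $G$ that contains $\ker h$ with finite index. This is so when $\ker h$ is a-T-menable.

\begin{thmx}\label{thmC}
Let $\Gamma$ be the direct limit of a sequence $\Gamma_1\to\Gamma_2\to\cdots$ of countable groups that embed coarsely into Hilbert space. The connecting maps need not be injective.
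\begin{enumerate}
\item The $\tau$-assembly map of $\Gamma$ is injective for all coefficients.
\item If $h\colon G\to\Gamma$ has the maximal good kernel property, then the relative map $\mu_\tau$ is injective for all coefficients.
\item If the groups $\Gamma_k$ are a-T-menable and the connecting maps are surjective, then the $\tau$-assembly map of $\Gamma$ is bijective for all separable coefficients.
\end{enumerate}
\end{thmx}

For instance, (1) and (2) apply when $\Gamma$ is a direct limit of hyperbolic groups, such as the groups containing expanders that are constructed in \cite{Osa}. They also apply to the counterexamples to the reduced Baum--Connes conjecture studied in \cite{Yu}. For $\tau=\max$, passage to direct limits is due to Bartels, Echterhoff and L\"uck \cite{BEL} and was used for injectivity in \cite{Yu}. What is new is that it works for the smallest exact completion.

We give two further applications. The first concerns the group algebra $C^*_\tau(\Gamma)=\C\rtimes_\tau\Gamma$. The equality $C^*_\E(\Gamma)=C^*_{red}(\Gamma)$ was asserted for all groups in \cite{BEW2}, but the argument has a gap, recorded in the erratum to that paper.

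The second concerns the weak containment problem of Anantharaman-Delaroche \cite{AD}: must an action on a locally compact space be amenable if its full and reduced crossed products agree? The answer is yes for exact groups \cite{Mat,BEW3}. It is no for groupoids \cite{Wil}, and for actions of certain non-discrete groups on noncommutative algebras \cite{BEW3}.

\begin{thmx}\label{thmD}\leavevmode
\begin{enumerate}
\item There is a finitely generated torsion-free group $\Gamma$ such that, for every $\tau$, the map $K_0(C^*_\tau(\Gamma))\to K_0(C^*_{red}(\Gamma))$ is not injective. In particular $C^*_\E(\Gamma)\ne C^*_{red}(\Gamma)$.
\item There is a finitely generated group $\Gamma$ with a non-amenable action on a second countable locally compact space $X$ such that $C_0(X)\rtimes_{\max}\Gamma=C_0(X)\rtimes_{red}\Gamma$.
\end{enumerate}
\end{thmx}

We do not decide whether the maximal strong Novikov conjecture holds for all groups. Theorem \ref{thmB} identifies two conjectures, and it is a statement about all coefficients at once.

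Section 2 contains the definitions. Section 3 contains the key estimate, a formula for the maximal norm on $\ell^\infty(\Omega)\rtimes F$ when $F$ is a free group. Theorems \ref{thmA}, \ref{thmB} and \ref{thmC} are proved in Section 4, and Theorem \ref{thmD} in Section 5.

\section{Relative assembly maps for exact crossed products}

In this section we record two consequences of exactness, describe a change of groups for coefficient algebras, and define the relative assembly map.

We write $\Gamma$-algebra for $\Gamma$-$C^*$-algebra. Coefficients need not be separable. For non-separable coefficients the domain of an assembly map is the direct limit over the separable invariant subalgebras. Maximal crossed products commute with direct limits. Hence a maximal assembly map that is injective for all separable coefficients is injective for all coefficients.

\subsection{Two consequences of exactness}

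A $\Gamma$-algebra has \emph{weak containment} if its maximal and reduced crossed products agree.

\begin{lem}\label{lem:exact}\leavevmode
\begin{enumerate}
\item If $B$ is an equivariant quotient of a $\Gamma$-algebra with weak containment, then $B\rtimes_{\max}\Gamma=B\rtimes_\tau\Gamma$.
\item If $B$ is the direct limit of a sequence of $\Gamma$-algebras $B_k$ with surjective equivariant connecting maps, then $B\rtimes_\tau\Gamma=\varinjlim B_k\rtimes_\tau\Gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $I$ be an invariant ideal of a $\Gamma$-algebra $D$. By exactness, $(D/I)\rtimes_\tau\Gamma$ is the quotient of $D\rtimes_\tau\Gamma$ by the closure of $C_c(\Gamma,I)$. The same holds for the maximal crossed product. If $D$ has weak containment, then $D\rtimes_\tau\Gamma=D\rtimes_{\max}\Gamma$, and (1) follows. For (2), take $D=B_1$ and note that the kernel of $B_1\to B$ is the closure of the union of the kernels of $B_1\to B_k$.
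\end{proof}

\subsection{Change of groups}

Let $\pi\colon H\to\Gamma$ be a homomorphism from a discrete group, possibly uncountable, and let $B$ be an $H$-algebra. The formulas
\[
(w\phi)(x)=w\cdot\phi(x\pi(w)),\qquad(\gamma\phi)(x)=\phi(\gamma^{-1}x)
\]
define commuting actions of $H$ and $\Gamma$ on $C_0(\Gamma,B)$. So
\[
\pi_!B=C_0(\Gamma,B)\rtimes_{\max}H
\]
is a $\Gamma$-algebra. Write $\lambda$ and $\rho$ for the left and right regular representations of $\Gamma$.

\begin{lem}\label{lem:shriek}\leavevmode
\begin{enumerate}
\item There is a natural isomorphism
\[
(\pi_!B)\rtimes_{\max}\Gamma\cong\K(\ell^2\Gamma)\otimes(B\rtimes_{\max}H).
\]
If $(\sigma,u)$ is a covariant representation of $(B,H)$, then $\id\otimes(\sigma\rtimes u)$ corresponds to the representation
\[
f\otimes b\mapsto f\otimes\sigma(b),\qquad w\mapsto\rho_{\pi(w)}\otimes u_w,\qquad\gamma\mapsto\lambda_\gamma\otimes1.
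\]
\item For a $\Gamma$-algebra $D$ there is a natural equivariant isomorphism $\pi_!(B\otimes_{\max}D)\cong(\pi_!B)\otimes_{\max}D$. In particular $\id_!D\cong\K(\ell^2\Gamma)\otimes D$, with $\Gamma$ acting on the first factor by $\Ad\lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), take the crossed product by $\Gamma$ first. This gives $\K(\ell^2\Gamma)\otimes B$. The action of $H$ on the first factor is $\Ad(\rho\circ\pi)$, so it can be untwisted.

For (2), consider the automorphism of $C_0(\Gamma,B\otimes_{\max}D)$ that applies $x$ to the factor $D$ over the point $x\in\Gamma$. It removes the action of $H$ on $D$ and introduces the action of $\Gamma$ on $D$.
\end{proof}

\subsection{The relative assembly map}

Let $h\colon G\to\Gamma$ be a homomorphism and $A$ a $\Gamma$-algebra, regarded also as a $G$-algebra. In \cite{DTXY}, $C^*_{\max}(G,\Gamma,A)$ is the suspension of the mapping cone of $A\rtimes_{\max}G\to A\rtimes_{\max}\Gamma$. We use two properties of the map $\mu_{\max}$ constructed there. It is natural in $A$, and it fits into a morphism of long exact sequences whose other terms are the maximal assembly maps of $G$ and $\Gamma$.

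Let $R_h(A)$ be the suspension of the mapping cone of the natural map $h_!A\to\id_!A$. Lemma \ref{lem:shriek} gives
\begin{align}
R_h(A)\rtimes_{\max}\Gamma&\cong\K(\ell^2\Gamma)\otimes C^*_{\max}(G,\Gamma,A),\label{eq:cone}\\
R_h(A\otimes D)&\cong R_h(A)\otimes D\quad\text{for nuclear $\Gamma$-algebras }D.\label{eq:proj}
\end{align}

\begin{defn}
Put $C^*_\tau(G,\Gamma,A)=R_h(A)\rtimes_\tau\Gamma$. The \emph{relative $\tau$-assembly map}
\[
\mu_\tau\colon K^{G,\Gamma}_*(\uE G,\uE\Gamma,A)\longrightarrow K_*(C^*_\tau(G,\Gamma,A))
\]
is $\mu_{\max}$ followed by the map induced by \eqref{eq:cone} and the quotient map.
\end{defn}

If $\Gamma$ is exact and $\ker h$ is amenable, then $C^*_\E(G,\Gamma,A)$ is a stabilization of the reduced relative group algebra of \cite{DTXY}. The absolute $\tau$-assembly map is likewise the maximal one followed by the quotient map.

\section{A norm formula for actions of free groups}

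In this section $F$ is the free group on an arbitrary set $S$, and $F$ acts on a set $\Omega$. We write $u_w$ for the canonical unitaries in $\ell^\infty(\Omega)\rtimes_{\max}F$.

\subsection{Atomic representations}

\begin{defn}
Choose $n\geq1$ and arbitrary functions $V_s\colon\Omega\to U(n)$ for $s\in S$. Let $\ell^\infty(\Omega)$ act on $\ell^2(\Omega,\C^n)$ by multiplication, and put
\[
(u_s\zeta)(\omega)=V_s(\omega)\zeta(s^{-1}\omega).
\]
Since $F$ is free, this defines a representation of $\ell^\infty(\Omega)\rtimes_{\max}F$. We call such representations \emph{atomic}, and we let $\Pi$ be the direct sum of all of them.
\end{defn}

We shall show that $\Pi$ is faithful. When $\Omega$ is a point, this is Choi's theorem that $C^*_{\max}(F)$ is residually finite dimensional \cite{Choi}. Our proof adapts Pisier's proof of Kirchberg's theorem \cite{Pis}, which treats linear expressions by a factorization of Haagerup type and then uses multiplicative domains. The additional point is that the factorization can be found pointwise on $\Omega$ with a uniform bound. The factors therefore lie in $\ell^\infty(\Omega)$, and they control every representation.

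\begin{lem}\label{lem:factor}
Let $T$ be a finite subset of $S\cup\{e\}$ containing $e$. Let $x=\sum_{s\in T}b_su_s$ with $b_s\in M_n(\ell^\infty(\Omega))$, and suppose that $\|(\id\otimes\Pi)(x)\|\le1$. Then there are $X_s,Y_s\in M_n(\ell^\infty(\Omega))$ such that
\begin{equation}\label{eq:certificate}
\begin{pmatrix}X_s&b_s\\b_s^*&Y_s\end{pmatrix}\geq0,\qquad
\sum_{s\in T}X_s\le1,\qquad\sum_{s\in T}u_s^*Y_su_s\le1.
\end{equation}
\end{lem}

\begin{proof}
Call a pair $\varepsilon=(s,\omega)\in T\times\Omega$ an edge, and put
\[
r(\varepsilon)=\omega,\qquad d(\varepsilon)=s^{-1}\omega,\qquad b_\varepsilon=b_s(\omega).
\]
The function $u_s^*Y_su_s$ is $\omega\mapsto Y_s(s\omega)$. So we must find matrices $X_\varepsilon,Y_\varepsilon\in M_n(\C)$ with
\begin{equation}\label{eq:block}
\begin{pmatrix}X_\varepsilon&b_\varepsilon\\b_\varepsilon^*&Y_\varepsilon\end{pmatrix}\geq0
\end{equation}
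for every edge, and with
\begin{equation}\label{eq:sums}
\sum_{r(\varepsilon)=\omega}X_\varepsilon\le1,\qquad\sum_{d(\varepsilon)=\omega}Y_\varepsilon\le1
\end{equation}
for every $\omega\in\Omega$.

\emph{Step 1: a trace inequality.} Let $(P_\omega)$ and $(Q_\omega)$ be finitely supported families of positive $n\times n$ matrices, and put $c_\varepsilon=Q_{r(\varepsilon)}^{1/2}\,b_\varepsilon\,P_{d(\varepsilon)}^{1/2}$. We claim that
\begin{equation}\label{eq:trace}
2\sum_\varepsilon\tr|c_\varepsilon|\le\sum_\omega\tr(P_\omega+Q_\omega).
\end{equation}
Identify $\C^n\otimes\C^n$ with $M_n(\C)$, with the Hilbert--Schmidt norm. In an atomic representation with fiber $\C^n$, the element $x$ acts on $\ell^2(\Omega,M_n(\C))$ by
\[
(x\xi)(\omega)=b_e(\omega)\xi(\omega)+\sum_{s\ne e}b_s(\omega)\,\xi(s^{-1}\omega)\,W_s(\omega).
\]
Here $W_s(\omega)$ is the transpose of $V_s(\omega)$, so it is an arbitrary unitary. Take $\xi(\omega)=P_\omega^{1/2}$ and $\eta(\omega)=Q_\omega^{1/2}W(\omega)^*$, where $W(\omega)$ is another arbitrary unitary. Then
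\[
\langle x\xi,\eta\rangle=\sum_\omega\Big(\tr\big(W(\omega)c_{(e,\omega)}\big)+\sum_{s\neq e}\tr\big(W_s(\omega)W(\omega)c_{(s,\omega)}\big)\Big).
\]
Choose first $W(\omega)$ and then the $W_s(\omega)$ so that each trace equals the corresponding $\tr|c_\varepsilon|$. By hypothesis,
\[
2\sum_\varepsilon\tr|c_\varepsilon|\le2\|\xi\|\,\|\eta\|\le\|\xi\|^2+\|\eta\|^2,
\]
which is \eqref{eq:trace}.

\emph{Step 2: finitely many edges.} Fix a finite set of edges, and let $\Omega_0$ be the set of their endpoints. In this step only these edges are used. Let $\mathcal C$ be the set of families $(X_\omega,Y_\omega)_{\omega\in\Omega_0}$ of self-adjoint matrices such that
\[
X_\omega\geq\sum_{r(\varepsilon)=\omega}X_\varepsilon,\qquad Y_\omega\geq\sum_{d(\varepsilon)=\omega}Y_\varepsilon
\]
for some solution $(X_\varepsilon,Y_\varepsilon)$ of \eqref{eq:block}. The set $\mathcal C$ is nonempty and convex, and it is stable under the addition of positive families. It is closed, because a bound on $(X_\omega,Y_\omega)$ bounds the positive matrices $X_\varepsilon$ and $Y_\varepsilon$.

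Suppose that the constant family $(1,1)$ is not in $\mathcal C$. By separation there are self-adjoint matrices $Q_\omega,P_\omega$ with
\begin{equation}\label{eq:separate}
\inf_{\mathcal C}\ \sum_\omega\tr(Q_\omega X_\omega+P_\omega Y_\omega)>\sum_\omega\tr(Q_\omega+P_\omega).
\end{equation}
They are positive, since $\mathcal C$ is stable under the addition of positive families. Adding a small positive multiple of the identity to each of them does not decrease the left side, so we may assume that they are invertible. Define $c_\varepsilon$ as in Step 1, and put
\[
X_\varepsilon=Q_{r(\varepsilon)}^{-1/2}\,|c_\varepsilon^*|\,Q_{r(\varepsilon)}^{-1/2},\qquad
Y_\varepsilon=P_{d(\varepsilon)}^{-1/2}\,|c_\varepsilon|\,P_{d(\varepsilon)}^{-1/2}.
\]
These satisfy \eqref{eq:block}, because $\left(\begin{smallmatrix}|c^*|&c\\c^*&|c|\end{smallmatrix}\right)\geq0$ for every matrix $c$. They give a point of $\mathcal C$ at which the sum on the left of \eqref{eq:separate} equals $2\sum_\varepsilon\tr|c_\varepsilon|$. This contradicts \eqref{eq:trace}. Hence \eqref{eq:block} and \eqref{eq:sums} can be solved for every finite set of edges.

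\emph{Step 3: all edges.} In these solutions $0\le X_\varepsilon,Y_\varepsilon\le1$. Each of the conditions \eqref{eq:block} and \eqref{eq:sums} is closed and involves finitely many edges. Tychonoff's theorem therefore gives a solution for all edges at once. The functions $X_s(\omega)=X_{(s,\omega)}$ and $Y_s(\omega)=Y_{(s,\omega)}$ are bounded, and they satisfy \eqref{eq:certificate}.
\end{proof}

\begin{prop}\label{prop:faithful}
The representation $\Pi$ is faithful on $\ell^\infty(\Omega)\rtimes_{\max}F$.
\end{prop}

\begin{proof}
Write $\mathcal U=\ell^\infty(\Omega)\rtimes_{\max}F$, and represent it faithfully on a Hilbert space $\mathcal H$. Let $x$ be as in Lemma \ref{lem:factor}. For $\xi,\eta\in\mathcal H^n$, the inequalities \eqref{eq:certificate} give
\[
|\langle x\xi,\eta\rangle|\le\sum_{s\in T}\langle X_s\eta,\eta\rangle^{1/2}\langle Y_su_s\xi,u_s\xi\rangle^{1/2}\le\|\eta\|\,\|\xi\|.
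\]
Thus $\Pi$ is completely isometric on the subspace $E$ spanned by $\ell^\infty(\Omega)$ and the spaces $\ell^\infty(\Omega)u_s$, $s\in S$.

The inverse $\Pi(E)\to\mathcal U$ is a unital complete contraction. By Arveson's extension theorem it extends to a unital completely positive map $\Phi\colon\Pi(\mathcal U)\to B(\mathcal H)$. Let $v$ be one of the $u_s$ or a unitary in $\ell^\infty(\Omega)$. Then $\Phi(\Pi(v))=v$ is unitary, so $\Pi(v)$ lies in the multiplicative domain of $\Phi$. Such elements generate $\Pi(\mathcal U)$. Hence $\Phi$ is a $*$-homomorphism, and $\Phi\circ\Pi=\id$.
\end{proof}

\subsection{Algebras with weak containment}

\begin{prop}\label{prop:weak}
Let $\pi\colon F\to\Gamma$ be a homomorphism from a free group, and let $F$ act on $\Gamma$ by left translation through $\pi$. Then the $\Gamma$-algebra $\pi_!\ell^\infty(\Gamma)$ has weak containment.
\end{prop}

\begin{proof}
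By Lemma \ref{lem:shriek}(1), each atomic representation of $\ell^\infty(\Gamma)\rtimes_{\max}F$ gives a representation of $(\pi_!\ell^\infty(\Gamma))\rtimes_{\max}\Gamma$ on
\[
\ell^2\Gamma\otimes\ell^2(\Gamma,\C^n)=\ell^2(\Gamma\times\Gamma,\C^n).
\]
By Proposition \ref{prop:faithful} these representations are jointly faithful. It remains to show that each of them is regular.

Let $L_\gamma$ be the subspace of functions supported on $\{(x,y):xy=\gamma\}$. The algebra $C_0(\Gamma)\otimes\ell^\infty(\Gamma)$ acts by multiplication, and $w\in F$ moves the point $(x,y)$ to $(x\pi(w)^{-1},\pi(w)y)$. So each $L_\gamma$ is invariant under $\pi_!\ell^\infty(\Gamma)$. The unitary $\lambda_{\gamma'}\otimes1$ maps $L_\gamma$ onto $L_{\gamma'\gamma}$. The representation is therefore the regular representation induced from $L_e$.
\end{proof}

\section{The proofs of the main results}

\subsection{Comparison of the crossed products}

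\begin{proof}[Proof of Theorem \ref{thmA}]
Suppose first that $B$ is unital and that there is an equivariant unital $*$-homomorphism $m$ from $\ell^\infty(\Gamma)$ to the center of $B$. Let $F$ be the free group on the disjoint union of $\Gamma$ and the unitary group of $B$. Define $\pi\colon F\to\Gamma$ by sending each generator $\gamma\in\Gamma$ to itself and each unitary of $B$ to $e$.

We define a map
\[
\pi_!\ell^\infty(\Gamma)\longrightarrow\id_!B=(C_0(\Gamma)\otimes B)\rtimes_{\max}\Gamma
\]
as follows. Send $f\otimes f'\in C_0(\Gamma)\otimes\ell^\infty(\Gamma)$ to $f\otimes m(f')$. Send the generator $\gamma$ to the corresponding canonical unitary multiplier, and send the generator $v\in B$ to the multiplier $1\otimes v$. These assignments are covariant because $m$ is equivariant and has central range. The resulting $*$-homomorphism is $\Gamma$-equivariant. It is onto because $B$ is spanned by its unitaries.

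By Lemma \ref{lem:shriek}(2), $B\otimes\K_\Gamma$ is therefore an equivariant quotient of $\pi_!\ell^\infty(\Gamma)\otimes\K(\ell^2\mathbb N)$. The latter has weak containment by Proposition \ref{prop:weak}. By Lemma \ref{lem:exact}(1), the maximal and the $\tau$-crossed product of $B\otimes\K_\Gamma$ agree. By Morita compatibility, so do those of $B$.

In general, let $\theta$ be the given completely positive map. Let $B_1$ be the $C^*$-algebra of multipliers generated by $B$ and the range of $\theta$, and put $B_2=B_1\otimes\ell^\infty(\Gamma)$. Since $B$ is an invariant ideal of $B_1$, the map $B\rtimes_{\max}\Gamma\to B_1\rtimes_{\max}\Gamma$ is injective.

The inclusion $B_1\to B_2$ has the equivariant unital completely positive left inverse $b\otimes f\mapsto b\,\theta(f)$. The maximal crossed product is functorial for such maps \cite{BEW1}, so $B_1\rtimes_{\max}\Gamma\to B_2\rtimes_{\max}\Gamma$ is injective too. The first case applies to $B_2$. Hence the injective map
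\[
B\rtimes_{\max}\Gamma\longrightarrow B_2\rtimes_{\max}\Gamma=B_2\rtimes_\tau\Gamma
\]
factors through $B\rtimes_\tau\Gamma$. This proves the theorem.
\end{proof}

\subsection{The equivalence of the two conjectures}

We now use the device of Higson \cite{Hig}. Let $Z$ be the state space of $\ell^\infty(\Gamma)$. Evaluation of states defines an equivariant unital completely positive map $\ell^\infty(\Gamma)\to C(Z)$. So Theorem \ref{thmA} gives
\begin{equation}\label{eq:Z}
(B\otimes C(Z))\rtimes_{\max}\Gamma=(B\otimes C(Z))\rtimes_\tau\Gamma
\end{equation}
for every $\Gamma$-algebra $B$.

\begin{lem}\label{lem:Higson}
The inclusion $\iota\colon A\to A\otimes C(Z)$ induces isomorphisms on the domains of the assembly maps of $\Gamma$, of $G$ and of $h$.
\end{lem}

\begin{proof}
The algebra $C(Z)$ is the direct limit of the algebras $C(Z')$, where $Z'$ runs over the state spaces of the separable unital invariant subalgebras of $\ell^\infty(\Gamma)$. Each $Z'$ is compact, convex and metrizable, and the action on it is affine. It is therefore equivariantly contractible for every finite subgroup of $G$ or of $\Gamma$.

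A map of separable coefficient algebras that induces isomorphisms on the $K$-theory of the crossed products by all finite subgroups induces an isomorphism on the domain of the assembly map \cite{Hig,CEO}. Passing to the limit gives the assertion for $\Gamma$ and for $G$. The five lemma gives it for $h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Since $\mu_\tau$ factors through $\mu_{\max}$, injectivity of the former implies injectivity of the latter. For the converse we treat the relative case. By \eqref{eq:proj} and \eqref{eq:Z} with $B=R_h(A)$, the quotient map
\[
R_h(A\otimes C(Z))\rtimes_{\max}\Gamma\longrightarrow C^*_\tau(G,\Gamma,A\otimes C(Z))
\]
is an isomorphism. So $\mu_{\max}$ and $\mu_\tau$ have the same kernel for the coefficients $A\otimes C(Z)$.

Suppose that $\mu_\tau(z)=0$ for the coefficients $A$. By naturality $\mu_\tau(\iota_*z)=0$, and hence $\mu_{\max}(\iota_*z)=0$. If $\mu_{\max}$ is injective for the coefficients $A\otimes C(Z)$, then $\iota_*z=0$. Lemma \ref{lem:Higson} then gives $z=0$.

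The absolute case is the same, using \eqref{eq:Z} with $B=A$. The argument is unchanged after tensoring with $\mathbb Q$.
\end{proof}

\subsection{Direct limits of groups}

Let $\Gamma=\varinjlim\Gamma_k$, with structure maps $\psi_k\colon\Gamma_k\to\Gamma$. The next lemma is a form of the continuity argument of \cite{BEL}.

\begin{lem}\label{lem:limit}
If the maximal assembly map of each $\Gamma_k$ is injective for all coefficients, then so is that of $\Gamma$. The same holds for surjectivity.
\end{lem}

\begin{proof}
Let $A$ be a $\Gamma$-algebra. The universal property gives $A\rtimes_{\max}\Gamma=\varinjlim A\rtimes_{\max}\Gamma_k$, and maximal assembly maps are natural for homomorphisms of groups. This proves the assertion on surjectivity.

Let $z\in K_*^\Gamma(\uE\Gamma,A)$. It comes from $K_*^{\Gamma'}(X,A)$, where $\Gamma'$ is a finitely generated subgroup and $X$ is a connected Rips complex of $\Gamma'$. Let $\Lambda$ be the group of all lifts of elements of $\Gamma'$ to the universal cover $\widetilde X$. It acts properly and cocompactly on $\widetilde X$, so it is finitely presented. The kernel of $\Lambda\to\Gamma'$ acts freely on $\widetilde X$, so $K_*^\Lambda(\widetilde X,A)\cong K_*^{\Gamma'}(X,A)$. The homomorphism $\Lambda\to\Gamma$ lifts to some $\Gamma_k$. Thus $z$ is the image of a class $z_k\in K_*^{\Gamma_k}(\uE\Gamma_k,A)$.

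If $\mu_{\max}(z)=0$, then $\mu_{\max}(z_k)$ vanishes at some later stage $l$. By hypothesis the image of $z_k$ in $K_*^{\Gamma_l}(\uE\Gamma_l,A)$ is zero, and so $z=0$.
\end{proof}

\begin{lem}\label{lem:relative}
Suppose that $h$ has the maximal good kernel property, and let $A$ be separable. Then the relative map $\mu_{\max}$ with coefficients $A$ is isomorphic to the maximal assembly map of $\Gamma$ with coefficients $R_h(A)$.
\end{lem}

\begin{proof}
We use the Dirac morphism $\mathsf D\in KK^\Gamma(\mathsf P,\C)$ of Meyer and Nest \cite{MN}. The algebra $\mathsf P$ may be taken nuclear, and it lies in the localizing subcategory generated by the algebras induced from finite subgroups. The morphism $\mathsf D$ is invertible on restriction to each finite subgroup. For every separable $B$, the maximal assembly map of $\Gamma$ is isomorphic to
\begin{equation}\label{eq:MN}
\mathsf D_*\colon K_*((B\otimes\mathsf P)\rtimes_{\max}\Gamma)\longrightarrow K_*(B\rtimes_{\max}\Gamma).
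\end{equation}

By the long exact sequences and the five lemma, both sides of the relative assembly map are homotopy invariant, stable and split exact in $A$. They are therefore functors on $KK^\Gamma$, and $\mu_{\max}$ is natural for $KK^\Gamma$-morphisms \cite{Tho}. As in Lemma \ref{lem:Higson}, the morphism $A\otimes\mathsf P\to A$ induces an isomorphism on the domain of $\mu_{\max}$.

We claim that $\mu_{\max}$ is bijective for the coefficients $A\otimes\mathsf P$. By the five lemma it suffices to prove this for the absolute maps of $\Gamma$ and $G$. For $\Gamma$ it is part of \cite{MN}. For $G$ it suffices to replace $\mathsf P$ by an algebra induced from a finite subgroup $L\subset\Gamma$. The resulting $G$-algebra is a direct sum of algebras induced from the subgroups $h^{-1}(\gamma L\gamma^{-1})$, and these contain $\ker h$ with finite index. The claim now follows from the good kernel property and the compatibility of assembly maps with induction \cite{CE}, as in \cite[Section 5]{DTXY}.

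Thus $\mu_{\max}$ for $A$ is isomorphic to the map
\[
K_*(C^*_{\max}(G,\Gamma,A\otimes\mathsf P))\longrightarrow K_*(C^*_{\max}(G,\Gamma,A)).
\]
By \eqref{eq:cone} and \eqref{eq:proj}, this is \eqref{eq:MN} with $B=R_h(A)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
For a coarsely embeddable group the reduced assembly map, and hence the maximal one, is injective for all coefficients \cite{STY}. By Lemma \ref{lem:limit} the maximal assembly map of $\Gamma$ is injective for all coefficients. By Lemma \ref{lem:relative} so is the relative map in (2). Theorem \ref{thmB} now gives (1) and (2).

For (3), let $A$ be separable. By Higson and Kasparov \cite{HK}, the maximal assembly map of $\Gamma_k$ is bijective, and $A$ is $KK^{\Gamma_k}$-equivalent to a proper $\Gamma_k$-algebra $A'$. By Lemma \ref{lem:limit} the maximal assembly map of $\Gamma$ is bijective. It remains to show that
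\begin{equation}\label{eq:compare}
K_*(B\rtimes_{\max}\Gamma)\longrightarrow K_*(B\rtimes_\tau\Gamma)
\end{equation}
is bijective for $B=A$.

The map \eqref{eq:compare} is natural for $KK^\Gamma$-morphisms, by the descent theorem for exact Morita compatible crossed products \cite{BGW}. Put $A_k=(\psi_k)_!A\otimes\K(\ell^2\mathbb N)$. The functor $(\psi_k)_!$ is homotopy invariant, stable and split exact, so $A_k$ is $KK^\Gamma$-equivalent to $(\psi_k)_!A'$. If $A'$ is proper over the space $X$, then $(\psi_k)_!A'$ is proper over $X/\ker\psi_k$, and so all its crossed products agree. Hence \eqref{eq:compare} is bijective for $B=A_k$.

The connecting maps $A_k\to A_{k+1}$ are onto, and the direct limit is $\id_!A\otimes\K(\ell^2\mathbb N)=A\otimes\K_\Gamma$. By Lemma \ref{lem:exact}(2), the map \eqref{eq:compare} is bijective for $A\otimes\K_\Gamma$. By Morita compatibility it is bijective for $A$.
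\end{proof}

\section{Applications to group algebras and weak containment}

\subsection{The minimal exact group algebra}

Let $\beta\in K_0(C^*(\Z^2))$ be the Bott class of rank zero. The following statement is contained in \cite{HS} for the maximal algebra. For finitely presented groups and the minimal exact algebra it is contained in \cite{ABES}. We use the same idea of twisting by a small multiple of a cocycle, and Lemma \ref{lem:exact} makes finite presentation unnecessary.

\begin{prop}\label{prop:bott}
Let $i\colon\Z^2\to\Gamma$ be injective, and let $c\in H^2(\Gamma;\Z)$ satisfy $k=\langle i^*c,[T^2]\rangle\ne0$. Then $i_*\beta$ has infinite order in $K_0(C^*_\tau(\Gamma))$.
\end{prop}

\begin{proof}
Represent $c$ by a normalized cocycle, and put $\lambda^t_\gamma\delta_x=e^{2\pi itc(\gamma,x)}\delta_{\gamma x}$. For $0\le\epsilon\le1$ let $D_\epsilon=C([0,\epsilon],\K_\Gamma)$, where $\Gamma$ acts over the point $t$ by $\Ad(\lambda^t\otimes1)$. Then $D_0=\K_\Gamma$ is the direct limit of the $D_{1/m}$ under restriction. By Lemma \ref{lem:exact}(2) and Morita compatibility,
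\[
K_0(C^*_\tau(\Gamma))=\varinjlim_mK_0(D_{1/m}\rtimes_\tau\Gamma).
\]
Evaluation at $t\le\epsilon$ maps $D_\epsilon\rtimes_\tau\Gamma$ to the stabilization of the twisted algebra $C^*_{red}(\Gamma,e^{-2\pi itc})$. Let $\tr_t$ be the canonical trace of that algebra.

The algebra $D_1\rtimes\Z^2$ is the stabilization of a continuous field of rotation algebras over $[0,1]$. By Elliott's theorem \cite{Ell}, $\beta$ extends to a class $b\in K_0(D_1\rtimes\Z^2)$ whose trace at $t$ is $\pm kt$. Suppose that $n\,i_*\beta=0$. Then $n\,i_*b$ vanishes in $K_0(D_{1/m}\rtimes_\tau\Gamma)$ for some $m$. Applying $\tr_{1/m}$ gives $nk/m=0$, so $n=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmD}(1)]
The main theorem of \cite{OAI} provides a finitely generated torsion-free group $\Gamma$, an injective homomorphism $i\colon\Z^2\to\Gamma$ and a class $c\in H^2(\Gamma;\Z)$ such that $\langle i^*c,[T^2]\rangle=1$ and $i_*\beta=0$ in $K_0(C^*_{red}(\Gamma))$. By Proposition \ref{prop:bott}, $i_*\beta$ is nonzero in $K_0(C^*_\tau(\Gamma))$.
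\end{proof}

\subsection{Weak containment without amenability}

We combine Proposition \ref{prop:faithful} with Willett's idea \cite{Wil} of using very large finite quotients of free groups. Three known results are needed.
\begin{enumerate}
\item[(a)] (Osajda \cite{Osa}.) There is an expander sequence $(Y_k)$ of bounded degree, with a reduced labelling by a finite set $S$, that has the following property. If the label of a reduced path in $Y_k$ is also read along a different path in $\bigsqcup_jY_j$, then the path has length less than $\operatorname{girth}(Y_k)/6$.
\item[(b)] (Gruber and Sisto \cite{GS}.) If a labelled graph satisfies the condition $Gr'(1/6)$, then each component embeds isometrically, with convex image, in the Cayley graph of the group it defines. In this condition, two occurrences of a word count as a piece only if no label preserving automorphism carries one to the other.
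\item[(c)] (Lubotzky and Shalom \cite{LS}.) For a finitely generated free group, the representations that factor through finite quotients are jointly faithful on the full $C^*$-algebra.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thmD}(2)]
\emph{The group.} After a maximal tree is chosen, a linear combination of paths in $Y_k$ becomes a matrix $b$ over the group ring of the free group $\pi_1Y_k$. The paths of length at most $k$ span a finite dimensional space of such matrices. By (c) and Dini's theorem, there is a finite quotient $N_k$ of $\pi_1Y_k$ such that on this space
\begin{equation}\label{eq:deep}
\|b\|_{\max}\le(1+1/k)\,\|b\|_{\ell^2(N_k)}.
\end{equation}
Let $\widehat Y_k\to Y_k$ be the corresponding normal cover, with the induced labelling. Two occurrences of a word with the same projection differ by a deck transformation. So (a) shows that $\bigsqcup_k\widehat Y_k$ satisfies $Gr'(1/6)$. Let $\Gamma$ be the group it defines. By (b) we may regard $\widehat Y_k$ as a convex subgraph of the Cayley graph. Then $N_k$ becomes a subgroup of $\Gamma$ that preserves $\widehat Y_k$.

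\emph{The action.} Let $\Gamma$ act on $\Omega=\bigsqcup_kN_k\backslash\Gamma$ by right translation. Let $p\in\ell^\infty(\Omega)$ be the characteristic function of the vertex set $Y=\bigsqcup_kN_k\backslash\widehat Y_k$ of $\bigsqcup_kY_k$. Let $B$ be the closed ideal of $\ell^\infty(\Omega)$ generated by the translates of $p$. Then $p$ is a full projection in $B\rtimes_{\max}\Gamma$.

\emph{Weak containment.} It suffices to show that $\|a\|_{\max}=\|a\|_{red}$ for $a\in p\,C_c(\Gamma,B)\,p$. If $s_1\cdots s_l$ is a geodesic word for $\gamma$, then convexity gives
\[
pu_\gamma p=(pu_{s_1}p)\cdots(pu_{s_l}p).
\]
Thus $a$ is a polynomial, of degree at most $m$ say, in the elements $pu_s^{\pm1}p$ with coefficients in $\ell^\infty(Y)$. On $Y_k$ this polynomial defines a linear combination $b_k$ of paths of length at most $m$. The regular representation attached to the orbit $N_k\backslash\Gamma$, compressed by $p$, acts on $\ell^2(\widehat Y_k)$. Hence
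\[
\|b_k\|_{\ell^2(N_k)}\le\|a\|_{red}.
\]

Fix $K\geq m$, and split $a=a'+a''$ according to the invariant subsets of $\Omega$ given by $k\le K$ and $k>K$. The element $a'$ lies in a finite dimensional corner, which has only one $C^*$-norm.

The maximal norm of $a''$ is at most the norm of the same polynomial in $\ell^\infty(\Omega)\rtimes_{\max}F$, where $F$ is the free group on $S$. By Proposition \ref{prop:faithful}, that norm is the supremum over atomic representations. In an atomic representation the polynomial involves only the unitaries on the edges of the graphs $Y_k$. It therefore acts as the direct sum of the $b_k$ for $k>K$, each evaluated in a unitary representation of $\pi_1Y_k$. By \eqref{eq:deep},
\[
\|a''\|_{\max}\le\sup_{k>K}\|b_k\|_{\max}\le(1+1/K)\,\|a\|_{red}.
\]
Since $\|a\|_{\max}$ is the larger of $\|a'\|_{\max}$ and $\|a''\|_{\max}$, letting $K\to\infty$ gives the claim.

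\emph{Non-amenability.} If the action on the spectrum of $B$ were amenable, then $B\rtimes_{\max}\Gamma$ would be nuclear. So would be the image of its corner at $p$ in the natural representation on $\ell^2(Y)$. Adding the compact operators to this image gives the uniform Roe algebra of the coarse disjoint union of the $Y_k$. That algebra is nuclear only if the space has property A \cite[Theorem 5.5.7]{BO}, which an expander does not have.

\emph{Second countability.} Start with the separable invariant subalgebra of $B$ generated by $p$. The maximal norm is continuous under direct limits. So we can enlarge any separable invariant subalgebra $B'$ to another one in which a countable dense subset of $C_c(\Gamma,B')$ has the same maximal norms as in $B$. Iterating gives a separable invariant subalgebra $C_0(X)\subset B$ containing $p$ such that $C_0(X)\rtimes_{\max}\Gamma\to B\rtimes_{\max}\Gamma$ is injective. Then $C_0(X)$ has weak containment. The inclusion $C_0(X)\subset B$ is nondegenerate, so amenability of the action on $X$ would imply amenability of the action on the spectrum of $B$. This completes the proof.
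\end{proof}

\begin{rmk}
With noncommutative coefficients, every non-exact countable group gives an example. If $\pi\colon F\to\Gamma$ is onto, then $\pi_!\ell^\infty(\Gamma)$ has weak containment by Proposition \ref{prop:weak}. It has $\K(\ell^2\Gamma)\otimes\ell^\infty(\Gamma)$ as an equivariant quotient. Amenability passes to quotients and is Morita invariant \cite{BEW3}, and the action on $\ell^\infty(\Gamma)$ is amenable only if $\Gamma$ is exact \cite{Oz}.
\end{rmk}

\begin{thebibliography}{99}

\bibitem{AD} C. Anantharaman-Delaroche, \emph{Amenability and exactness for dynamical systems and their $C^*$-algebras}, Trans. Amer. Math. Soc. 354 (2002).

\bibitem{ABES} P. Antonini, A. Buss, A. Engel and T. Siebenand, \emph{Strong Novikov conjecture for low degree cohomology and exotic group $C^*$-algebras}, Trans. Amer. Math. Soc. 374 (2021); corrected version arXiv:1905.07730v3.

\bibitem{BEL} A. Bartels, S. Echterhoff and W. L\"uck, \emph{Inheritance of isomorphism conjectures under colimits}, in: $K$-theory and noncommutative geometry, Eur. Math. Soc., 2008.

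\bibitem{BGW} P. Baum, E. Guentner and R. Willett, \emph{Expanders, exact crossed products, and the Baum--Connes conjecture}, Ann. $K$-Theory 1 (2016).

\bibitem{BO} N. Brown and N. Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations}, Amer. Math. Soc., 2008.

\bibitem{BEW1} A. Buss, S. Echterhoff and R. Willett, \emph{Exotic crossed products and the Baum--Connes conjecture}, J. Reine Angew. Math. 740 (2018).

\bibitem{BEW2} A. Buss, S. Echterhoff and R. Willett, \emph{The minimal exact crossed product}, Doc. Math. 23 (2018); erratum, Doc. Math. 26 (2021).

\bibitem{BEW3} A. Buss, S. Echterhoff and R. Willett, \emph{Amenability and weak containment for actions of locally compact groups on $C^*$-algebras}, Mem. Amer. Math. Soc. 301 (2024).

\bibitem{CE} J. Chabert and S. Echterhoff, \emph{Permanence properties of the Baum--Connes conjecture}, Doc. Math. 6 (2001).

\bibitem{CEO} J. Chabert, S. Echterhoff and H. Oyono-Oyono, \emph{Going-down functors, the K\"unneth formula, and the Baum--Connes conjecture}, Geom. Funct. Anal. 14 (2004).

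\bibitem{Choi} M.-D. Choi, \emph{The full $C^*$-algebra of the free group on two generators}, Pacific J. Math. 87 (1980).

\bibitem{DTXY} J. Deng, G. Tian, Z. Xie and G. Yu, \emph{$K$-theory of relative group $C^*$-algebras and the relative Novikov conjecture}, arXiv:2110.10859.

\bibitem{Ell} G. Elliott, \emph{On the $K$-theory of the $C^*$-algebra generated by a projective representation of a torsion-free discrete abelian group}, in: Operator algebras and group representations I, Pitman, 1984.

\bibitem{GWY} G. Gong, Q. Wang and G. Yu, \emph{Geometrization of the strong Novikov conjecture for residually finite groups}, J. Reine Angew. Math. 621 (2008).

\bibitem{GS} D. Gruber and A. Sisto, \emph{Infinitely presented graphical small cancellation groups are acylindrically hyperbolic}, Ann. Inst. Fourier 68 (2018).

\bibitem{HS} B. Hanke and T. Schick, \emph{The strong Novikov conjecture for low degree cohomology}, Geom. Dedicata 135 (2008).

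\bibitem{Hig} N. Higson, \emph{Bivariant $K$-theory and the Novikov conjecture}, Geom. Funct. Anal. 10 (2000).

\bibitem{HK} N. Higson and G. Kasparov, \emph{$E$-theory and $KK$-theory for groups which act properly and isometrically on Hilbert space}, Invent. Math. 144 (2001).

\bibitem{HLS} N. Higson, V. Lafforgue and G. Skandalis, \emph{Counterexamples to the Baum--Connes conjecture}, Geom. Funct. Anal. 12 (2002).

\bibitem{LS} A. Lubotzky and Y. Shalom, \emph{Finite representations in the unitary dual and Ramanujan groups}, Contemp. Math. 347, Amer. Math. Soc., 2004.

\bibitem{Mat} M. Matsumura, \emph{A characterization of amenability of group actions on $C^*$-algebras}, J. Operator Theory 72 (2014).

\bibitem{MN} R. Meyer and R. Nest, \emph{The Baum--Connes conjecture via localisation of categories}, Topology 45 (2006).

\bibitem{OAI} OpenAI, \emph{A torsion-free counterexample to reduced Baum--Connes injectivity}, preprint, 23 September 2026, github.com/openai/math.

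\bibitem{Osa} D. Osajda, \emph{Small cancellation labellings of some infinite graphs and applications}, Acta Math. 225 (2020).

\bibitem{Oz} N. Ozawa, \emph{Amenable actions and exactness for discrete groups}, C. R. Acad. Sci. Paris 330 (2000).

\bibitem{Pis} G. Pisier, \emph{A simple proof of a theorem of Kirchberg and related results on $C^*$-norms}, J. Operator Theory 35 (1996).

\bibitem{STY} G. Skandalis, J.-L. Tu and G. Yu, \emph{The coarse Baum--Connes conjecture and groupoids}, Topology 41 (2002).

\bibitem{Tho} K. Thomsen, \emph{The universal property of equivariant $KK$-theory}, J. Reine Angew. Math. 504 (1998).

\bibitem{TXY} G. Tian, Z. Xie and G. Yu, \emph{On the relative Novikov conjecture for coarsely embeddable groups}, arXiv:2310.00379.

\bibitem{Wil} R. Willett, \emph{A non-amenable groupoid whose maximal and reduced $C^*$-algebras are the same}, M\"unster J. Math. 8 (2015).

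\bibitem{Yu} G. Yu, \emph{Projections in reduced group $C^*$-algebras with prescribed trace values in $(0,1)$}, arXiv:2610.35674.

\end{thebibliography}

\end{document}
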